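\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\x}{\mathbf x}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{Towers of bubbles and the failure of a priori bounds for subcritical elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study positive solutions of
$$-\Delta u=f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,$$
where $\Omega\subset\R^N$ is smooth and bounded. De Figueiredo, Lions and Nussbaum conjectured in 1982 that, in a convex domain, they are uniformly bounded whenever $f$ is superlinear and Sobolev subcritical.

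We disprove this conjecture. For each $N\ge3$ we construct one smooth convex function $f$, satisfying the Ambrosetti--Rabinowitz condition, for which the positive solutions form an unbounded set in \emph{every} smooth bounded domain. The growth of $f$ exceeds $t^{N/(N-2)}$ by a factor which diverges as slowly as we wish, and this is optimal. For $N=2$ the same construction works just above exponential growth. The solutions are towers of bubbles of arbitrary length.
\end{abstract}

\section{Introduction}

This paper is about the Dirichlet problem
\begin{equation}\label{P}
\begin{cases}-\Delta u=f(u)&\text{in }\Omega\\ u>0&\text{in }\Omega\\ u=0&\text{on }\partial\Omega,\end{cases}
\end{equation}
where $\Omega\subset\R^N$, $N\ge2$, is a smooth bounded domain and $f$ is locally Lipschitz and superlinear:
\begin{equation}\label{super}
\liminf_{t\to+\infty}\frac{f(t)}t>\lambda_1(\Omega).
\end{equation}
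We write $F(t)=\int_0^tf$ and $p_*=\frac N{N-2}$, with $p_*=+\infty$ if $N=2$.

Problem \eqref{P} has an \emph{a priori bound} if its classical solutions form a bounded subset of $L^\infty(\Omega)$. Such bounds are what allows degree theory and global continuation to be applied to \eqref{P}. For $N\ge3$ the natural growth restriction is
\begin{equation}\label{sub}
\lim_{t\to+\infty}f(t)\,t^{-\frac{N+2}{N-2}}=0 .
\end{equation}

Brezis and Turner \cite{bt} obtained a priori bounds when $f(t)=o(t^{\frac{N+1}{N-1}})$. Gidas and Spruck \cite{gs} reached all subcritical exponents, for $f$ asymptotic to a power. De Figueiredo, Lions and Nussbaum \cite{dln} proved the bound in convex domains under \eqref{super}, \eqref{sub} and the further assumption
\begin{equation}\label{extra}
\limsup_{t\to+\infty}\frac{tf(t)-\vartheta F(t)}{t^2f(t)^{2/N}}\le0\qquad\text{for some }\vartheta\in\Big[0,\frac{2N}{N-2}\Big).
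\end{equation}
They conjectured that \eqref{extra} can be removed; see also \cite{lions} and the introduction of \cite{cp}.

Later work has enlarged the class of admissible nonlinearities. Castro and Pardo \cite{cp} treated critical powers divided by suitable powers of a logarithm. Castro, Mavinga and Pardo \cite{cmp} reduced the question to a bound in $L^{2N/(N-2)}$. Souplet \cite{s23} and Quittner and Souplet \cite{qs} extended the rescaling method to nonlinearities without scale invariance, such as regularly varying ones. In the plane, the inequality of Brezis and Merle \cite{bm} gives bounds when $\log f(t)=o(t)$, whereas the counterpart of \eqref{sub} is $\log f(t)=o(t^2)$.

The negative results we know of, in the subcritical range, concern equations with rough $x$-dependent coefficients \cite{bm,s05} or differential inequalities \cite{t}. There one can choose the solution first and define the coefficient afterwards. In particular, Taliaferro \cite{t} found that $t^{p_*}$, and exponential growth if $N=2$, are the thresholds for estimates near an isolated singularity of $0\le-\Delta u\le f(u)$.

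For the autonomous problem \eqref{P} two questions have, to our knowledge, remained open:
\begin{itemize}
\item[(Q1)] \emph{do \eqref{super} and \eqref{sub} imply an a priori bound, at least in convex domains?}
\item[(Q2)] \emph{if not, which growth restriction does?}
\end{itemize}
The answer to (Q1) is negative, in every domain. Given $L:[0,+\infty)\to[1,+\infty)$, set
\begin{equation}\label{Phi}
\Phi(t)=t^{p_*}L(t)\quad\text{if }N\ge3,\qquad\qquad\Phi(t)=e^{tL(t)}\quad\text{if }N=2.
\end{equation}

\begin{theorem}\label{main}
Let $N\ge2$ and $1<q<p_*$, and assume that $L(t)\to+\infty$ as $t\to+\infty$. There exists a convex function $f\in C^\infty(\R)$, vanishing exactly on $(-\infty,0]$, with
\begin{equation}\label{fprop}
tf'(t)\ge qf(t)\quad\text{for }t>0,\qquad\qquad f(t)\le\Phi(t)\quad\text{for large }t,
\end{equation}
such that in every smooth bounded domain $\Omega\subset\R^N$ problem \eqref{P} has classical solutions $u_k$ with
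$$\|u_k\|_\infty\to+\infty\qquad\text{and}\qquad\|\nabla u_k\|_2\to+\infty.$$
Moreover, there is $\xi\in\Omega$ such that $u_k$ converges, locally uniformly in $\ol\Omega\setminus\{\xi\}$, to an unbounded distributional solution $u_\infty$, and $f(u_k)\to f(u_\infty)$ in $L^1(\Omega)$.
\end{theorem}

The first inequality in \eqref{fprop} gives \eqref{super} and the Ambrosetti--Rabinowitz condition $tf\ge(q+1)F$. For $L(t)=\log(e+t)$, the second gives \eqref{sub}. The divergence of $L$ cannot be dropped:

\begin{theorem}\label{end}
Let $N\ge3$ and let $\Omega$ be convex, with positive principal curvatures. If $f\ge0$ is locally Lipschitz and nondecreasing, satisfies \eqref{super}, and $f(t)=O(t^{p_*})$ as $t\to+\infty$, then \eqref{P} has an a priori bound.
\end{theorem}

The case $f(t)=o(t^{p_*})$ is contained in \cite{dln}. Together, the two theorems answer (Q2) for $N\ge3$, in such domains and for nondecreasing $f$ and $L$: \emph{the restriction $f\le\Phi$ forces an a priori bound if and only if $L$ is bounded}. For $N=2$ we do not treat the borderline $\log f(t)=O(t)$.

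\begin{remark}\label{idea}
The general picture of a tower of bubbles comes from the work of Battaglia and Pistoia \cite{bp} on singular Liouville systems, which builds on \cite{gp,mpw}. In their towers, the inner bubbles act on the outer ones as a Dirac source. This produces a recursion for the masses, and towers of every length exist when the recursion never stops.

Here is the analogous count for $N\ge3$; it serves only as motivation. Suppose that $f(t)\approx k_jt^{p_*}$ near some heights $\gamma_j\to+\infty$, and that $f(t)/t^{p_*}$ is small in between. A bubble of height $\gamma_j$ has mass of order $k_j^{-(N-2)/2}$. A source of mass $m$ looks like $m|x|^{2-N}$, so on its way down through the height $\gamma_j$ its mass changes by
$$m\longmapsto m+c\,k_j\,m^{p_*}.$$
If the $k_j$ are of order one, the available mass is used up after finitely many steps. This is the mechanism of Theorem \ref{end}. If $k_j\to+\infty$ fast, each new bubble is so light that it crosses all lower heights almost unchanged, and the tower never has to stop. Unlike in \cite{bp}, the equation has no small parameter, and the sources are weak enough to leave the outer profiles unchanged to leading order.
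\end{remark}

\begin{remark}
Our bubble is a smooth version of the core of the plasma problem, see \cite{fw,dy}. Bubbles have been placed on top of a regular solution in critical problems, for instance in \cite{rv,gmnp}. We also use the classical finite dimensional variational reduction, in a form which can be iterated without any nondegeneracy assumption on $\Omega$.
\end{remark}

\begin{example}\label{ex}
Let $N=3$, $n_j=2^{6^j}$, and $\psi(t)=t^2e^{-1/t}$ for $t>0$, $\psi(t)=0$ for $t\le0$. For almost every large $\mu$, the function
$$f(t)=\psi(t)+\sum_{j\ge1}n_j^{11}\,\psi\big(n_j^{-3}t-\mu\big)$$
has an unbounded set of positive solutions in every smooth bounded domain. It is $O(t^{11/3})$, while the critical exponent is $5$. See Remark \ref{exproof}.
\end{example}

Section \ref{ansatz} defines $f$ and sets up the equations for adding one bubble to a tower. Section \ref{proof} solves them by a contraction argument and proves Theorem \ref{main}. The estimates it uses are in Sections \ref{errors} and \ref{linear}. Theorem \ref{end} is proved in Section \ref{border}, and the bubble is constructed in the Appendix.

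\section{The ansatz}\label{ansatz}

Let $\Gamma$ be the fundamental solution of $-\Delta$, with $\Gamma(x)=-\frac1{2\pi}\log|x|$ if $N=2$. Let $G(x,y)=\Gamma(x-y)+H(x,y)$ be the Green function of $\Omega$. We write $G\nu$ and $H\nu$ for the corresponding integral operators, and $C^1_0(\ol\Omega)$ for the $C^1$ functions vanishing on $\partial\Omega$. Set
$$\psi(t)=t^qe^{-1/t}\quad\text{for }t>0,\qquad\qquad\psi(t)=0\quad\text{for }t\le0.$$
This function is smooth. For $t>0$ it satisfies $t\psi'\ge q\psi$, $\psi'\le Ct^{q-1}$ and
$$\psi''=t^{q-4}e^{-1/t}\big(q(q-1)t^2+2(q-1)t+1\big)>0.$$

The bubble is the radial decreasing solution $V$ of $-\Delta V=\psi(V)$ in $\R^N$ given by Proposition \ref{bubble}. It is positive exactly in a ball $B_R$. We put
$$\sigma_*=\psi(V)\in C_c^\infty(\R^N),\qquad M=\int\sigma_*,\qquad\mu_*=M\Gamma(R).$$
By Newton's theorem and by symmetry,
\begin{equation}\label{V}
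V=\Gamma*\sigma_*-\mu_*,\qquad\Big(\int\partial_i\sigma_*\,\partial_lV\Big)_{i,l}=K\,\mathrm{Id},\qquad K=\frac1N\int\psi'(V)|\nabla V|^2>0.
\end{equation}

\subsection{The choice of the parameters}

The $j$-th bubble will have mass $M\delta_j$ and radius $R\rho_j$. Set
$$a_j=\delta_j\rho_j^{2-N},\qquad\kappa_j=\begin{cases}0&\text{if }N\ge3\\ \frac1{2\pi}\log\frac1{\rho_j}&\text{if }N=2,\end{cases}\qquad\gamma_j=a_j(\mu_*+\kappa_jM).$$
Thus $\delta_j\Gamma(\rho_jy)=a_j(\Gamma(y)+\kappa_j)$ and $\gamma_j=M\delta_j\Gamma(R\rho_j)$. The nonlinearity is
\begin{equation}\label{f}
f=\sum_{j\ge0}f_j,\qquad f_0=\psi,\qquad f_j(t)=\frac{\delta_j}{\rho_j^N}\,\psi\Big(\frac{t-\gamma_j}{a_j}\Big)\quad\text{for }j\ge1.
\end{equation}
Write $f_{<j}=\sum_{i<j}f_i$, and let $\Lambda_j$ be the least number $\ge1$ such that
$$f_{<j}(t)+tf_{<j}'(t)\le\Lambda_jt^q\qquad\text{for all }t>0.$$
After replacing $L(t)$ with $\min\{\inf_{t'\ge t}L(t'),\log(e+t)\}$, we may assume that $L$ is nondecreasing and $L(t)\le\log(e+t)$.

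\begin{lemma}\label{param}
The parameters can be chosen so that $1\le\gamma_1<\gamma_2<\dots$,
\begin{equation}\label{lim}
\Lambda_j\delta_j^{q-1}\to0,\qquad\frac{\rho_j}{\delta_j}\to0,\qquad\delta_j\gamma_j\to+\infty,\qquad\frac{\gamma_{j+1}}{\gamma_j}\to+\infty,
\end{equation}
and $f$ is smooth, convex, and satisfies \eqref{fprop}.
\end{lemma}

\begin{proof}
Suppose that $f_{<j}$ has been defined. Fix $\delta_j>0$ with $\Lambda_j\delta_j^{q-1}\le1/j$. As $\rho_j\to0$ we have $\gamma_j\to+\infty$. For $t\ge\gamma_j\ge1$, the bound $f_j(t)\le\delta_j\rho_j^{-N}(t/a_j)^q$ gives
\begin{align*}
f_j(t)&\le\delta_j^{1-p_*}a_j^{p_*-q}t^q\le C\delta_j^{1-p_*}t^{p_*}&&\text{if }N\ge3,\\
f_j(t)&\le R^2\delta_j^{1-q}\,t^q\,e^{4\pi t/(M\delta_j)}&&\text{if }N=2.
\end{align*}
So, for $t\ge\gamma_j$, the function $f_{<j+1}(t)$ is at most $C_jt^{p_*}$, respectively $e^{C_jt}$, where $C_j$ does not depend on $\rho_j$. Take $\rho_j\le\delta_j/j$ so small that $L(\gamma_j)\ge C_j$, $\delta_j\gamma_j\ge j$ and $\gamma_j>j\gamma_{j-1}$, with $\gamma_0=1$.

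Then \eqref{lim} holds and the sum \eqref{f} is locally finite. On $[\gamma_j,\gamma_{j+1}]$ we have $f=f_{<j+1}\le\Phi$. Finally, each $f_j$ is convex and $tf_j'\ge(t-\gamma_j)f_j'\ge qf_j$.
\end{proof}

\subsection{Admissible families}

Let $J(u)=\int_\Omega\big(\frac12|\nabla u|^2-F(u)\big)$. Solutions of \eqref{P} may be degenerate, so our induction is carried by families of solutions of a constrained problem.

\begin{definition}\label{adm}
Let $D\subset\R^n$ be a bounded open set, any two points of which are joined in $D$ by a path of uniformly bounded length. Let $Z=(Z_1,\dots,Z_n)$ be smooth functions of $(\theta,x)\in\R^n\times\ol\Omega$. A continuous map $\ol D\ni\theta\mapsto(u_\theta,c_\theta)\in C^1_0(\ol\Omega)\times\R^n$ is an \emph{admissible family} if (A1)--(A3) hold for all $\theta\in\ol D$, and (A4) holds:
\begin{itemize}
\item[(A1)] $-\Delta u_\theta=f(u_\theta)+c_\theta\cdot Z$ in $\Omega$, $\ \int_\Omega Zu_\theta=0$, and $\max u_\theta>0$;
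\item[(A2)] the only $(\phi,\dot c)\in C^1_0(\ol\Omega)\times\R^n$ with $-\Delta\phi=f'(u_\theta)\phi+\dot c\cdot Z$ and $\int_\Omega Z\phi=0$ is $(0,0)$;
\item[(A3)] the matrix $A(\theta)=\big(\int_\Omega u_\theta\,\partial_{\theta_i}Z_l\big)_{i,l}$ is invertible;
\item[(A4)] all minimum points of $I(\theta):=J(u_\theta)$ in $\ol D$ belong to $D$.
\end{itemize}
Its \emph{solution set} is the nonempty compact set $\mathcal S=\{u_\theta:\ I(\theta)=\min_{\ol D}I\}$.
\end{definition}

\begin{lemma}\label{grad}
Under (A1) and (A2), $I\in C^1(D)$ and $\nabla I(\theta)=-A(\theta)c_\theta$. If the family is admissible, every element of $\mathcal S$ solves \eqref{P}.
\end{lemma}

\begin{proof}
Consider the map
\begin{equation}\label{map}
(u,c)\longmapsto\Big(u-G[f(u)+c\cdot Z],\ \int_\Omega Zu\Big)
\end{equation}
on $C^1_0(\ol\Omega)\times\R^n$. Its derivative at $(u_\theta,c_\theta)$ is a compact perturbation of the identity, and is injective by (A2). By the implicit function theorem, the family is $C^1$ in $D$. Differentiating the constraint, we get
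$$\partial_{\theta_i}I=\int_\Omega(c_\theta\cdot Z)\,\partial_{\theta_i}u_\theta=-\int_\Omega u_\theta\,c_\theta\cdot\partial_{\theta_i}Z.$$
At a minimum point, (A3) and (A4) give $c_\theta=0$. Since $f\ge0$ and $u_\theta\not\equiv0$, the maximum principle gives $u_\theta>0$.
\end{proof}

The lowest floor of the tower is a least energy solution.

\begin{lemma}\label{base}
In every smooth bounded domain there exists an admissible family.
\end{lemma}

\begin{proof}
The function $f$ is bounded by a subcritical power if $N\ge3$, and by $C_\eps e^{\eps t^2}$ for every $\eps>0$ if $N=2$. Also $f'(0)=0$, $tf\ge(q+1)F$, and $f(t)/t$ is strictly increasing for $t>0$. The standard Nehari method \cite{sw} therefore gives the following. Each ray from the origin meets $\mathcal M=\{u\in H^1_0(\Omega)\setminus\{0\}:J'(u)u=0\}$ at most once. The set $\mathcal K$ of minimizers of $J$ on $\mathcal M$ is nonempty and consists of solutions of \eqref{P}. It is compact in $H^1_0(\Omega)$, and so in $C^1_0(\ol\Omega)$ by elliptic regularity.

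Let $\varphi_0>0,\varphi_1,\varphi_2,\dots$ be an orthonormal basis of Dirichlet eigenfunctions, ordered by eigenvalue. Let $E_n\subset H^1_0(\Omega)$ be the orthogonal complement of $\varphi_0,\dots,\varphi_n$. For $l=1,\dots,n$ put
$$Z_l=\varphi_l-\theta_l\varphi_0,\qquad\qquad\Pi_l(u)=\frac{\int_\Omega u\varphi_l}{\int_\Omega u\varphi_0}.$$
If $u\in\mathcal K$ and $\theta=\Pi(u)$, then $\{\phi\in H^1_0(\Omega):\int Z\phi=0\}=\R u\oplus E_n$.

Suppose that $u,\tilde u\in\mathcal K$ and $\Pi(u)=\Pi(\tilde u)$. Consider the quadratic form
$$Q(\phi)=\int_\Omega\big(|\nabla\phi|^2-W\phi^2\big),\qquad W=\int_0^1f'\big(u+t(\tilde u-u)\big)\,dt.$$
Since $W$ is uniformly bounded, $Q$ is positive definite on $E_n$ for large $n$. Moreover, $\|u-\tilde u\|_\infty\to0$ as $n\to+\infty$, uniformly over such pairs. Otherwise compactness would give two distinct proportional elements of $\mathcal K$. For $\tilde u=u$ we have $Q(u)\le-(q-1)\|\nabla u\|_2^2$. Hence we can fix $n$ so large that $Q(u)<0$ for all such pairs.

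It follows that $Q$ is nondegenerate on $\R u\oplus E_n$: test an element $\phi_-+\phi_+$ of its kernel with $\phi_+-\phi_-$. Since $\tilde u-u$ is in this kernel, $\Pi$ is injective on $\mathcal K$. Taking $\tilde u=u$, and using that the $Z_l$ are linearly independent, we get (A2) at each $u\in\mathcal K$.

Now apply the implicit function theorem to \eqref{map} at the points of $\mathcal K$. Since $\Pi^{-1}$ is continuous on the compact set $\Pi(\mathcal K)$, the local branches fit together. They give a continuous family $(u_\theta,c_\theta)$ on a neighborhood $\mathcal U$ of $\Pi(\mathcal K)$, equal to $(u,0)$ at $\theta=\Pi(u)$. After shrinking $\mathcal U$, (A2) holds and $\int u_\theta\varphi_0>0$. This gives (A1), and also (A3), because $A=-(\int u_\theta\varphi_0)\,\mathrm{Id}$.

Testing (A1) with $u_\theta$ shows that $u_\theta\in\mathcal M$. Thus $I(\theta)\ge\min_{\mathcal M}J$, with equality exactly when $\theta\in\Pi(\mathcal K)$. Cover $\Pi(\mathcal K)$ by finitely many open balls, with centers in $\Pi(\mathcal K)$ and closures in $\mathcal U$. Any connected component $D$ of their union satisfies (A4).
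\end{proof}

\subsection{Adding one bubble}\label{adding}

Fix an admissible family. We add to it the $j$-th bubble, centered at a point $\eta$, for large $j$. Fix a smooth connected $\Omega'\Subset\Omega$ which contains all maximum points of all the $u_\theta$. From now on
$$(\theta,\eta)\in\ol D\times\ol{\Omega'},$$
and we drop the index from $\delta_j,\rho_j,a_j,\kappa_j,\gamma_j$. Constants may depend on the family and on $\Omega$, but not on $j,\theta,\eta$. The symbol $o(1)$ refers to $j\to+\infty$ and is uniform in $\theta,\eta$.

Let $T=2+\max_\theta\|u_\theta\|_\infty$. Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $(-\infty,T]$ and $\chi=0$ on $[T+1,+\infty)$. Put $f^\flat=\chi f\in C_c^\infty(\R)$ and $g_j=(1-\chi)f_{<j}$. For large $j$,
\begin{equation}\label{split}
f=f^\flat+g_j+f_j\quad\text{on }(-\infty,\gamma_{j+1}],\qquad|g_j(t)|+|tg_j'(t)|\le C\Lambda_jt_+^q\,\mathbf 1_{\{t\ge T\}}.
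\end{equation}
The three terms act on the old tower, on the neck, and on the core of the new bubble. Each gets its own unknown.

Let $B=B_{2R}(0)$ and $d(x)=\rho+|x-\eta|$. Fix $s\in(\max\{2,q(N-2)\},N)$ if $N\ge3$, and $s=\frac12$ if $N=2$. The unknown is
$$\x=(w,c,\tau,\sigma,\mu,b)\in X:=C^1_0(\ol\Omega)\times\R^n\times C(\ol\Omega)\times C(\ol B)\times\R\times\R^N.$$
We extend $\sigma$ by zero and define the following functions, all of which are linear in $\x$:
\begin{gather*}
\nu_1=\delta d^{-s}\tau,\qquad\nu_2=\frac\delta{\rho^N}\,\sigma\Big(\frac{\cdot-\eta}\rho\Big),\qquad h=G(\nu_1+\nu_2),\qquad u=w+h,\\
\zeta=u-\Gamma*\nu_2=w+G\nu_1+H\nu_2,\qquad v(y)=\Gamma*\sigma(y)-\mu+\frac{\zeta(\eta+\rho y)-\zeta(\eta)}a.
\end{gather*}
We look for a zero of the $C^1$ map $\F_j:X\to X$ with components
\begin{align*}
\F_j^1&=w-G[f^\flat(u)+c\cdot Z],&\F_j^4&=\sigma-\psi(v)-b\cdot\nabla\sigma_*,\\
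\F_j^2&=\int_\Omega Zu,&\F_j^5&=\frac1{1+\kappa}\Big(\mu-\mu_*+\kappa\Big(\int_B\sigma-M\Big)+\frac{\zeta(\eta)}a\Big),\\
\F_j^3&=\tau-\delta^{-1}d^sg_j(u),&\F_j^6&=\int_Bv\,\nabla\sigma_*.
\end{align*}
Since $\Gamma*\nu_2(\eta+\rho y)=a\big(\Gamma*\sigma(y)+\kappa\int\sigma\big)$, the equation $\F^5_j=0$ means exactly that
\begin{equation}\label{uv}
u(\eta+\rho y)=\gamma+a\,v(y)\qquad\text{whenever }\eta+\rho y\in\ol\Omega.
\end{equation}

In the limit the three regions decouple. With $v_0=\Gamma*\sigma-\mu$, the limit map $\F_\infty$ is
\begin{align*}
\F_\infty^1&=w-G[f^\flat(w)+c\cdot Z],&\F_\infty^4&=\sigma-\psi(v_0)-b\cdot\nabla\sigma_*,\\
\F_\infty^2&=\int_\Omega Zw,&\F_\infty^5&=\begin{cases}\mu-\mu_*&\text{if }N\ge3\\ \int_B\sigma-M&\text{if }N=2,\end{cases}\\
\F_\infty^3&=\tau,&\F_\infty^6&=\int_Bv_0\,\nabla\sigma_*.
\end{align*}
By (A1), \eqref{V} and symmetry, it vanishes at the ansatz
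$$\x_\theta=(u_\theta,c_\theta,0,\sigma_*,\mu_*,0).$$

\section{Proof of the main theorem}\label{proof}

\begin{proposition}\label{contr}
For large $j$, the map $\F_j$ has a zero $\x=\x_\theta+o(1)$ which depends continuously on $(\theta,\eta)$, and $D\F_j(\x)$ is invertible.
\end{proposition}

\begin{proof}
By Proposition \ref{lin}, $\mathcal L_\theta=D\F_\infty(\x_\theta)$ has a uniformly bounded inverse. Consider $\mathcal T(\x)=\x-\mathcal L_\theta^{-1}\F_j(\x)$. The derivative $D\F_\infty$ is Lipschitz on bounded sets, uniformly in $\theta$. By Proposition \ref{err}, there is therefore $r>0$ such that, for large $j$,
$$\|D\mathcal T\|\le\tfrac12\quad\text{on }\ol B_r(\x_\theta),\qquad\qquad\mathcal T(\x_\theta)=\x_\theta+o(1).$$
So $\mathcal T$ is a contraction of this ball, and its fixed point is $\x_\theta+o(1)$. For fixed $j$ and $\x$, $\mathcal T(\x)$ is continuous in $(\theta,\eta)$, hence so is the fixed point. Finally, $D\F_j=\mathcal L_\theta(\mathrm{Id}-D\mathcal T)$ is invertible.
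\end{proof}

Let $u=u_{\theta,\eta}$, $c$, $b$, $v$ correspond to this zero. We add to $Z$ the $N$ components of
$$Y(\eta,x)=\frac\delta{\rho^N}\,(\nabla\sigma_*)\Big(\frac{x-\eta}\rho\Big).$$

\begin{proposition}\label{step}
For large $j$, the map $(\theta,\eta)\mapsto(u,(c,b))$ is an admissible family on $D\times\Omega'$, with constraints $(Z,Y)$. Let $\widetilde{\mathcal S}_j$ be its solution set and let $\eps>0$. If $j$ is large, every $u\in\widetilde{\mathcal S}_j$ satisfies
\begin{equation}\label{big}
\max u\ge\gamma_j,\qquad\qquad\|\nabla u\|_2^2\ge\tfrac12M\delta_j\gamma_j,
\end{equation}
and there are $\bar u\in\mathcal S$ and a maximum point $\xi$ of $\bar u$ such that
\begin{equation}\label{close}
\|f(u)-f(\bar u)\|_1\le\eps,\qquad\qquad|u-\bar u|\le\eps\quad\text{in }\Omega\setminus\ol B_\eps(\xi).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: property (A1).} By Lemma \ref{core}, $v=V+o(1)$ uniformly on $B$. We claim that $v<0$ outside $B$.

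If $N\ge3$, the same lemma gives $v=V+o(1)$ wherever $v$ is defined, and $V\le V(2R)<0$ outside $B$. If $N=2$, then $V=-\frac M{2\pi}\log\frac{|y|}R$ outside $B$, and $\zeta$ is bounded in $C^1(\ol\Omega)$. Hence
$$v(y)\le-\frac M{4\pi}\log\frac{|y|}R+C\,\frac{\rho|y|}\delta\qquad\text{for }2R\le|y|\le\frac{\operatorname{diam}\Omega}\rho.$$
The right-hand side is convex in $|y|$. It is negative at both endpoints, because $\rho/\delta\to0$ and $\delta\log\frac1\rho\to+\infty$. This proves the claim.

By \eqref{uv}, $f_j(u)$ vanishes outside $\eta+\rho B$, and $\gamma\le\max u\le C\gamma<\gamma_{j+1}$. The equations $\F^3_j=0$ and $\F_j^4=0$ now read
\begin{equation}\label{nu}
\nu_1=g_j(u),\qquad\qquad\nu_2=f_j(u)+b\cdot Y.
\end{equation}
Together with $\F^1_j=0$ and \eqref{split}, they give $-\Delta u=f(u)+c\cdot Z+b\cdot Y$. The constraints follow from $\F^2_j=0$, $\F^6_j=0$ and $\int\nabla\sigma_*=0$.

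\emph{Step 2: property (A2).} Let $(\phi,\dot c,\dot b)$ solve the linearized constrained problem. Define
$$\dot w=G[(f^\flat)'(u)\phi+\dot c\cdot Z],\qquad\dot\tau=\delta^{-1}d^sg_j'(u)\phi,\qquad\dot\sigma=\psi'(v)\frac{\phi(\eta+\rho\,\cdot)}a+\dot b\cdot\nabla\sigma_*.$$
Choose $\dot\mu$ so that $\dot\x=(\dot w,\dot c,\dot\tau,\dot\sigma,\dot\mu,\dot b)$ satisfies $D\F^5_j\,\dot\x=0$. The functions associated with $\dot\x$ are then $\dot u=\phi$ and $\dot v=\phi(\eta+\rho\,\cdot)/a$. So $D\F_j(\x)\dot\x=0$. By Proposition \ref{contr}, $\dot\x=0$, hence $(\phi,\dot c,\dot b)=0$.

\emph{Step 3: property (A3).} Since $Z$ does not depend on $\eta$ and $Y$ does not depend on $\theta$, the new matrix is block diagonal. By Lemma \ref{pot}, $\|u-u_\theta\|_1=o(1)$, so the first block is $A(\theta)+o(1)$. By \eqref{uv} and \eqref{V}, the second is
$$-\frac{\delta a}\rho\int_Bv\,D^2\sigma_*=\frac{\delta a}\rho\big(K\,\mathrm{Id}+o(1)\big).$$
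Both are invertible.

\emph{Step 4: the gradient of $\widetilde I(\theta,\eta)=J(u_{\theta,\eta})$.} By Lemma \ref{grad},
\begin{equation}\label{gtheta}
\nabla_\theta\widetilde I=-(A(\theta)+o(1))(c_\theta+o(1))=\nabla I(\theta)+o(1).
\end{equation}
The same lemma and an integration by parts give $\nabla_\eta\widetilde I=-\int_\Omega(b\cdot Y)\nabla u$.

Put $\nu=\nu_1+\nu_2$. Since $u=0$ on $\partial\Omega$, we have $\int_\Omega(g_j+f_j)(u)\nabla u=0$. Since $\nabla\Gamma$ is odd, we have $\int\nu\,\nabla(\Gamma*\nu)=0$. So \eqref{nu} yields the exact identity
$$\nabla_\eta\widetilde I=-\int_\Omega\nu\,\nabla u=-\int_\Omega\nu\,\nabla(w+H\nu).$$

On the support of $\nu_1=g_j(u)$ we have $u\ge T$, hence $h\ge1$. By Lemma \ref{pot}, $\nu$ is thus supported in a ball of center $\eta$ and radius $o(1)$. Moreover
$$\|\nu_1\|_1\le C\delta\|\tau\|_\infty=o(\delta),\qquad\|\nu_2\|_1\le C\delta,\qquad\int\nu_2=\delta(M+o(1)).$$
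In particular $\nabla H\nu=O(\delta)$. Since $w=u_\theta+o(1)$ in $C^1(\ol\Omega)$, we conclude that
\begin{equation}\label{geta}
\nabla_\eta\widetilde I=-M\delta\big(\nabla u_\theta(\eta)+o(1)\big).
\end{equation}

\emph{Step 5: property (A4) and conclusion.} Integrate \eqref{gtheta} and \eqref{geta} along paths of bounded length. For suitable constants $C_j$ we obtain, uniformly on $\ol D\times\ol{\Omega'}$,
\begin{align*}
\widetilde I(\theta,\eta)&=C_j+I(\theta)+o(1),\\
\widetilde I(\theta,\eta)-\widetilde I(\theta,\eta')&=-M\delta\big(u_\theta(\eta)-u_\theta(\eta')+o(1)\big).
\end{align*}
Let $(\theta_j,\eta_j)$ be any minimum points of $\widetilde I$, and let $(\bar\theta,\xi)$ be the limit of a subsequence. By the first formula, $\bar\theta$ minimizes $I$, so $\bar\theta\in D$ and $\bar u:=u_{\bar\theta}\in\mathcal S$. By the second, $\xi$ is a maximum point of $\bar u$, so $\xi\in\Omega'$. This proves (A4) for large $j$.

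Along the same subsequence, $w\to\bar u$ uniformly, and $h\to0$ locally uniformly away from $\xi$. At a minimum point $b=0$, so $f(u)=f^\flat(u)+\nu\to f(\bar u)$ in $L^1(\Omega)$. This proves \eqref{close}. The first inequality in \eqref{big} was shown in Step 1, and the second follows from
$$\|\nabla u\|_2^2=\int_\Omega uf(u)\ge\gamma\int_\Omega f_j(u)=\delta\gamma\,(M+o(1)).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be given by Lemma \ref{param}; it does not depend on $\Omega$. Start from the family of Lemma \ref{base}, with solution set $\mathcal S_0$.

Suppose that the $k$-th family has been built, with solution set $\mathcal S_k$. Choose $\eps_k\in(0,1]$, with $\eps_k\le\eps_{k-1}/2$ if $k\ge1$, such that $3\eps_k\|\nabla u\|_\infty\le1$ for all $u\in\mathcal S_k$. Apply Proposition \ref{step} with $\eps=\eps_k$, taking $j>k$ so large that $\gamma_j\ge2+\max u$ for all $u\in\mathcal S_k$. This gives the next family, with solution set $\mathcal S_{k+1}$. By Lemma \ref{grad}, \eqref{big} and \eqref{lim}, any $u_k\in\mathcal S_k$ are solutions of \eqref{P} with $\|u_k\|_\infty\to+\infty$ and $\|\nabla u_k\|_2\to+\infty$.

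It remains to choose them coherently. Going backwards from an element of $\mathcal S_k$, we find chains of any finite length in which consecutive terms are related by \eqref{close}. This relation is closed and each $\mathcal S_k$ is compact. A diagonal argument gives $u_k\in\mathcal S_k$, with maximum points $\xi_k$, such that for every $k$
$$\|f(u_{k+1})-f(u_k)\|_1\le\eps_k,\qquad\qquad|u_{k+1}-u_k|\le\eps_k\quad\text{outside }\ol B_{\eps_k}(\xi_k).$$
Since $\max u_{k+1}\ge\max u_k+2$, we have $|\xi_{k+1}-\xi_k|\le\eps_k$. Thus $\xi_k$ converges to a point $\xi$, and $\ol B_{\eps_i}(\xi_i)\subset\ol B_{2\eps_k}(\xi_k)$ for $i\ge k$. For $k\ge1$ we have $\max u_k\ge2$, so the gradient bound gives $\ol B_{3\eps_k}(\xi_k)\subset\Omega$. In particular $\xi\in\Omega$.

Therefore $u_k\to u_\infty$ locally uniformly in $\ol\Omega\setminus\{\xi\}$, $f(u_k)\to f(u_\infty)$ in $L^1(\Omega)$, and $u_\infty=Gf(u_\infty)$. On $\partial B_{3\eps_k}(\xi_k)$ we have $u_\infty\ge u_k-2\ge\max u_k-3$, so $u_\infty$ is unbounded.
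\end{proof}

\begin{remark}\label{exproof}
The construction of the solutions uses only \eqref{lim} and the subcritical bound in Lemma \ref{base}. Example \ref{ex} corresponds to $q=2$, $\delta_j=n_j^{-1}$ and $\rho_j=n_j^{-4}$. Then $a_j=n_j^3$ and $\Lambda_{j+1}\le Cn_j^5$, so \eqref{lim} holds and $f(t)=O(t^{11/3})$. By the proof of Proposition \ref{bubble}, $\mu=\mu_*$ can be any large regular value of the function $\ell$ defined there. Sard's theorem concludes.
\end{remark}

\section{The error terms}\label{errors}

The aim of this section is the following estimate, in the notation of Section \ref{adding}.

\begin{proposition}\label{err}
There is $r_0>0$ such that
$$\sup_{\|\x-\x_\theta\|\le r_0}\Big(\|\F_j(\x)-\F_\infty(\x)\|+\|D\F_j(\x)-D\F_\infty(\x)\|\Big)=o(1).$$
\end{proposition}

It is the union of Lemmas \ref{outer}, \ref{neck} and \ref{core}. Below, $\dot\x\in X$ is a unit vector, and $\dot w,\dot h,\dot u$ are the associated functions.

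\subsection{The potential of the new bubble}

With $d_0=3(1+\operatorname{diam}\Omega)$, set
$$P=\delta d^{2-N}\quad\text{if }N\ge3,\qquad\qquad P=\delta\log\frac{d_0}d\quad\text{if }N=2.$$
Then $P\ge\delta/C$, $\|P\|_1\le C\delta$, and $P\to0$ uniformly on $\{|x-\eta|\ge r\}$ for every $r>0$. By the choice of $s$,
\begin{equation}\label{Pq}
P^q\le C\delta^qd^{-s}.
\end{equation}

\begin{lemma}\label{pot}
For all $\x\in X$ we have $|h|\le C\|\x\|P$. Moreover, there is $r_0\in(0,1]$ such that $h\ge C^{-1}P-C\delta$ whenever $\|\x-\x_\theta\|\le r_0$.
\end{lemma}

\begin{proof}
Write $h=\Gamma*\nu_2+H\nu_2+G\nu_1$ and $x=\eta+\rho y$. The support of $\nu_2$ stays away from $\partial\Omega$, so
\begin{equation}\label{H}
\|H\nu_2\|_{C^1(\ol\Omega)}\le C\delta\|\sigma\|_\infty.
\end{equation}

Let $N\ge3$. Since $2<s<N$, we have $\Gamma*(1+|\cdot|)^{-s}\le C(1+|\cdot|)^{2-s}$. By scaling,
\begin{equation}\label{G3}
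|G\nu_1|\le C\delta d^{2-s}\|\tau\|_\infty\le CP\|\tau\|_\infty.
\end{equation}
Also $\Gamma*\nu_2(x)=a\,\Gamma*\sigma(y)$ and $P=a(1+|y|)^{2-N}$. Both claims now follow from
$$|\Gamma*\sigma|\le C\|\sigma\|_\infty(1+|y|)^{2-N},\qquad\qquad\Gamma*\sigma_*\ge C^{-1}(1+|y|)^{2-N},$$
where for the lower bound we apply the first inequality to $\sigma-\sigma_*$.

Let $N=2$. Since $d^{-1/2}$ is bounded in $L^3(\Omega)$,
\begin{equation}\label{G2}
\|G\nu_1\|_{C^1(\ol\Omega)}\le C\delta\|\tau\|_\infty.
\end{equation}
Moreover $\Gamma*\sigma(y)=-\frac1{2\pi}\big(\int\sigma\big)\log(1+|y|)+O(\|\sigma\|_\infty)$. Hence $h=\frac1{2\pi}\big(\int\sigma\big)P+O(\delta\|\x\|)$, and $\int\sigma\ge M/2$ if $r_0$ is small.
\end{proof}

In the next three lemmas, convergence is in $C^1(\ol B_{r_0}(\x_\theta))$.

\subsection{The old tower}

\begin{lemma}\label{outer}
$\F^i_j-\F^i_\infty\to0$ for $i=1,2$.
\end{lemma}

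\begin{proof}
For $i=2$ the difference is linear, with norm at most $C\|P\|_1=o(1)$. For $i=1$, since $f^\flat\in C_c^\infty(\R)$,
$$|f^\flat(u)-f^\flat(w)|+|(f^\flat)'(u)-(f^\flat)'(w)|\,|\dot w|\le C\min\{1,P\}.$$
The only other term in the derivative is $(f^\flat)'(u)\dot h$. It vanishes unless $u\le T+1$, and in that case $P\le C$ by the lower bound in Lemma \ref{pot}. So it is also bounded by $C\min\{1,P\}$. Finally, $\min\{1,P\}\to0$ in $L^{N+1}(\Omega)$, and $G$ maps this space continuously into $C^1_0(\ol\Omega)$.
\end{proof}

\subsection{The neck}

This is where the new source crosses all the lower heights, as described in Remark \ref{idea}.

\begin{lemma}\label{neck}
$\F^3_j-\F^3_\infty\to0$.
\end{lemma}

\begin{proof}
We have $|w|\le T-1$. Where $u\ge T$ we therefore have $h\ge1$, so $u\le Th\le CP$ and $|\dot u|\le C(1+P)\le CP$. By \eqref{split} and \eqref{Pq},
$$\delta^{-1}d^s\big(|g_j(u)|+|g_j'(u)\dot u|\big)\le C\Lambda_j\delta^{-1}d^sP^q\le C\Lambda_j\delta^{q-1}.$$
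This tends to zero by \eqref{lim}.
\end{proof}

\subsection{The core}

\begin{lemma}\label{core}
If $N\ge3$, then $\|\zeta\|_\infty\le o(1)\,a\|\x\|$. If $N=2$, then $\|\zeta\|_{C^1(\ol\Omega)}\le C\|\x\|$. In both cases $\|v-v_0\|_{C(\ol B)}\le o(1)\|\x\|$, and $\F^i_j-\F^i_\infty\to0$ for $i=4,5,6$.
\end{lemma}

\begin{proof}
Let $N\ge3$. By \eqref{H} and \eqref{G3}, $\|\zeta\|_\infty\le Ca(a^{-1}+\rho^{N-s})\|\x\|$, and $a=\gamma/\mu_*\to+\infty$. This gives the claims on $\zeta$, $v-v_0$ and $\F^5_j$.

Let $N=2$. The bound on $\zeta$ follows from \eqref{H} and \eqref{G2}. It gives $|v-v_0|\le C\rho\delta^{-1}\|\x\|$ on $B$, and $\rho/\delta\to0$. The claim on $\F^5_j$ holds because $\kappa\to+\infty$ and $a\kappa=(\gamma-\delta\mu_*)/M\to+\infty$.

In both cases $v-v_0$ is linear in $\x$ and $\psi$ is smooth, so the claims for $i=4,6$ follow.
\end{proof}

\section{Linear theory}\label{linear}

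\begin{proposition}\label{lin}
The operators $\mathcal L_\theta=D\F_\infty(\x_\theta):X\to X$ are invertible, and $\|\mathcal L_\theta^{-1}\|\le C$ for $\theta\in\ol D$.
\end{proposition}

\begin{proof}
Each $\mathcal L_\theta$ is a compact perturbation of the identity, and it depends continuously on $\theta$ in a compact set. So it is enough to prove injectivity. Let $\mathcal L_\theta(w,c,\tau,\sigma,\mu,b)=0$.

\emph{Step 1: $w$, $c$ and $\tau$ vanish.} The third equation is $\tau=0$. Since $f^\flat=f$ near the range of $u_\theta$, the first two equations are those in (A2).

\emph{Step 2: $b=0$.} Put $z=\Gamma*\sigma-\mu$. The fourth equation gives
\begin{equation}\label{z}
-\Delta z=\sigma=\psi'(V)z+b\cdot\nabla\sigma_*\qquad\text{in }\R^N,
\end{equation}
because all terms vanish outside $B$. Now $\partial_lV=\Gamma*\partial_l\sigma_*$ and $\int\partial_l\sigma_*=0$, so
$$\int\sigma\,\partial_lV=\int(\Gamma*\sigma)\,\partial_l\sigma_*=\int z\,\partial_l\sigma_*=\int\psi'(V)z\,\partial_lV.$$
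Multiplying \eqref{z} by $\partial_lV$ and using \eqref{V}, we get $Kb_l=0$.

\emph{Step 3: $\sigma$ and $\mu$ vanish.} If $N\ge3$, the fifth equation is $\mu=0$, so $z\to0$ at infinity. If $N=2$, it is $\int\sigma=0$, so $z$ is bounded. By Proposition \ref{bubble}, $z=\beta\cdot\nabla V$ for some $\beta\in\R^N$. The sixth equation and \eqref{V} give $\beta=0$. Hence $z=0$, then $\sigma=0$, and finally $\mu=0$.
\end{proof}

\section{The borderline growth}\label{border}

We use the following fact from the first steps of the proof of \cite[Theorem 1.1]{dln}, which need no upper bound on $f$. If $\Omega$ is as in Theorem \ref{end} and $f\ge0$ is locally Lipschitz and satisfies \eqref{super}, then the solutions of \eqref{P} are uniformly bounded in a fixed neighborhood of $\partial\Omega$, and $\int_\Omega f(u)\le C$.

\begin{proof}[Proof of Theorem \ref{end}]
Suppose that $u_i$ are solutions with $\max u_i\to+\infty$. Along a subsequence, their maximum points converge to some $x_0\in\Omega$, and $f(u_i)$ converges weakly to a measure $\nu\ge0$. Also $u_i\to u=G\nu$ almost everywhere, and $u_i$ is bounded in $L^r(\Omega)$ for $r<p_*$. Set
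$$m=\nu(\{x_0\}),\qquad k(t)=\frac{f(t)}{(1+t)^{p_*}},\qquad k_\infty=\limsup_{t\to+\infty}k(t)<+\infty.$$

We first show that $m>0$ and $k_\infty>0$. The functions $U_i=1+u_i$ solve $-\Delta U_i=W_iU_i$, where $W_i=f(u_i)/U_i$. For every $\eps>0$,
$$W_i^{N/2}=k(u_i)^{\frac{N-2}2}f(u_i)\le(k_\infty+\eps)^{\frac{N-2}2}f(u_i)+C_\eps.$$
If $mk_\infty=0$, then $\limsup_i\|W_i\|_{L^{N/2}(B_\varrho(x_0))}\to0$ as $\varrho\to0$. We then argue as in \cite{bk}. Testing with $\chi^2U_i^{r-1}$, where $r>1$ and $\chi\in C_c^\infty(B_\varrho(x_0))$, gives
$$\|\chi U_i^{r/2}\|_{2p_*}^2\le C_r\int\big(|\nabla\chi|^2+W_i\chi^2\big)U_i^r.$$
For small $\varrho$, the last term is absorbed by H\"older's inequality. This improves a local bound in $L^r$ to one in $L^{rp_*}$. After finitely many steps, $f(u_i)$ is bounded in $L^N$ near $x_0$. So $u_i$ is bounded near $x_0$, a contradiction.

Thus $u\ge mG(\cdot,x_0)$ with $m>0$, and $|\{u\ge t\}|\ge c\,(m/t)^{p_*}$ for large $t$. Since $f$ is nondecreasing,
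$$\limsup_{t\to+\infty}\int_{\{u\ge t\}}f(u)\ge c\,k_\infty m^{p_*}>0.$$
But $f(u)\in L^1(\Omega)$ by Fatou's lemma, so the left-hand side is zero.
\end{proof}

\appendix
\section{Appendix}

Here we construct the bubble and describe the kernel of its linearization.

\begin{proposition}\label{bubble}
There is a smooth radial solution $V$ of $-\Delta V=\psi(V)$ in $\R^N$, with $V'(r)<0$ for $r>0$ and $V(R)=0$ for some $R>0$, which has the following property. Let $-\Delta z=\psi'(V)z$ in $\R^N$, with $z\to0$ at infinity if $N\ge3$, and $z$ bounded if $N=2$. Then $z=\beta\cdot\nabla V$ for some $\beta\in\R^N$.
\end{proposition}

\begin{proof}
Let $V_\alpha$ be the radial solution with $V_\alpha(0)=\alpha>0$. It is global and $V_\alpha'<0$ for $r>0$. As $\alpha\to+\infty$, the functions $\alpha^{-1}V_\alpha(\alpha^{(1-q)/2}r)$ converge in $C^1_{\rm loc}$ to the radial solution of $-\Delta U=U_+^q$ with $U(0)=1$. Since $q$ is subcritical, $U$ has a simple zero. So for large $\alpha$ the function $V_\alpha$ has a simple zero $R_\alpha$, and the smooth function
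$$\ell(\alpha)=-R_\alpha V_\alpha'(R_\alpha)$$
tends to $+\infty$. For $r\ge R_\alpha$,
$$V_\alpha=\frac{\ell(\alpha)}{N-2}\Big(\frac{R_\alpha^{N-2}}{r^{N-2}}-1\Big)\quad\text{if }N\ge3,\qquad\qquad V_\alpha=-\ell(\alpha)\log\frac r{R_\alpha}\quad\text{if }N=2.$$
Fix a large $\alpha$ with $\ell'(\alpha)\ne0$, and put $V=V_\alpha$, $R=R_\alpha$.

Let $z_k(r)$ be the coefficient of $z$ along a spherical harmonic of degree $k$. It is regular at the origin and solves
$$z_k''+\frac{N-1}rz_k'-\frac{k(k+N-2)}{r^2}z_k+\psi'(V)z_k=0.$$
The regular solutions of this equation form a one-dimensional space.

For $k=0$ this space is spanned by $\partial_\alpha V_\alpha$. That function tends to $-\ell'(\alpha)/(N-2)\ne0$ if $N\ge3$, and is unbounded if $N=2$. Hence $z_0=0$. For $k=1$ the space is spanned by $y=-V'>0$.

Let $k\ge2$, and suppose that $z_k>0$ on a maximal interval $(0,r_1)$. The function $\mathcal W=r^{N-1}(z_k'y-z_ky')$ vanishes at $0$, and
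$$\mathcal W'=\big(k(k+N-2)-(N-1)\big)r^{N-3}z_ky>0\qquad\text{on }(0,r_1).$$
If $r_1<+\infty$, then $\mathcal W(r_1)\le0$, which is impossible. If $r_1=+\infty$, then for $r\ge R$ the functions $z_k$ and $y$ are multiples of $r^{2-N-k}$ and $r^{1-N}$. So $\mathcal W\to0$ at infinity, which is again impossible. Hence $z_k=0$.
\end{proof}

\end{document}
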